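# A short proof of the uniform Mordell–Lang theorem for semiabelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of the uniform Mordell–Lang theorem for semiabelian varieties, due to Han, Luo and Yu. It uses no Shimura varieties, functional transcendence, adelic line bundles or equidistribution. It assumes neither the abelian case nor any case of the Bogomolov conjecture. The main new tools are a first-order computation with periods and a 2-adic determinant. The only Diophantine theorem we import is Rémond's generalized Vojta inequality.

## 1. Introduction

Let $K$ be an algebraically closed field of characteristic 0, and let
$$0\to\mathbb G_m^t\to G\xrightarrow{\pi}A\to0$$
be a semiabelian variety over $K$. Let $\bar G$ be its compactification with fibre $(\mathbb P^1)^t$, let $M$ be the boundary divisor, and let $L$ be the pull-back of an ample line bundle on $A$. Varieties are irreducible, and a *coset* is a translate of a connected algebraic subgroup.

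**Theorem 1.1.** *There is a constant $c=c(\dim G,d)$ with the following property. If $X\subset G$ is a closed subvariety with $\deg_{L+M}\bar X=d$, and $\Gamma\subset G(K)$ is a subgroup of finite rank $r$, then $X(K)\cap\Gamma$ is covered by at most $c^{r+1}$ cosets contained in $X$.*

**Previous results.** The qualitative statement is due to Faltings, Vojta and McQuillan [Fa, Vo, Mc]. Rémond proved Theorem 1.1 for tori [R2], and for abelian varieties with a constant depending also on the height of $A$ [R1]. That dependence was removed for curves by Dimitrov–Gao–Habegger and Kühne [DGH, Kü], and for all subvarieties of abelian varieties by Gao–Ge–Kühne [GGK].

Theorem 1.1 itself is due to Han–Luo–Yu [HLY]. They combine Rémond's Vojta inequality with a *gap principle*, which says that mutually close points of $X$ lie on a hypersurface section of bounded degree. Their proof uses mixed Shimura varieties, mixed Ax–Schanuel, the geometric Zilber–Pink theorem, adelic line bundles on quasi-projective varieties, and equidistribution in families. A second route to a semiabelian gap principle combines Hultberg [Hu] with Lin–Lu–Yap [LLY]. It uses Arakelov theory over globally valued fields and non-archimedean canonical measures.

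**What is new.** Our contribution is the proof, which makes three replacements.

1. Non-degeneracy of fibred powers was obtained from Ax–Schanuel in [Gao, HLY]. We obtain it by separating $z$ from $\bar z$ in one tangency equation (§3).
2. The uniform Bogomolov bound for parameters of bounded height was obtained by equidistribution in [Kü, GGK, HLY]. We obtain it by applying the product formula to one determinant (§5).
3. Positive-dimensional cosets were handled by geometric Zilber–Pink in [HLY]. We handle them by Noetherian induction on families (§8).

**What is assumed.** We use Rémond's generalized Vojta inequality [R4], in Dill's version [Di], stated below as Theorem 6.1. It concerns only points of large height, and it also underlies [HLY]. Everything else is standard geometry, notably Siu's bigness criterion, Fujita vanishing, resolution of singularities, intersection theory and Hilbert schemes.

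**Borrowed ideas.**

- The use of fibred powers, the Faltings–Zhang difference map, Siu's criterion and Lemma 2.1 follows [DGH, GGK].
- The two-scale count in §4 has a counterpart in [HLY].
- The extra term in the gap principle, and its use in place of Mumford's inequality, come from Yuan [Yu] and [HLY].
- Derivatives of Betti maps are related to Kodaira–Spencer maps in [ACZ].
- Section 5 draws on $p$-adic approaches to small points [AV, Ga], on the use of multiplication maps to reduce height errors [DP], and on the determinant method [HB].
- The line bundle in §6 and its homogeneity are those of Vojta and Rémond [Vo, R3].

## 2. Families and heights

### 2.1. Coordinates

Let $S\subset\mathbb A^\nu$ be a smooth closed subvariety over $\bar{\mathbb Q}\subset\mathbb C$. Let $\mathcal G$ be an extension of an abelian scheme $\mathcal A/S$ by $T=\mathbb G_m^t$, of relative dimension $\gamma=g+t$. A superscript $[m]$ denotes a fibred power over $S$. Line bundles are written additively. Implied constants depend only on the family.

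Locally over $\mathcal A$, the compactification $\bar{\mathcal G}$ is a product with $(\mathbb P^1)^t$, whose coordinates $\zeta_j$ satisfy
$$\zeta_j(x+y)=(\text{a local unit on }\mathcal A^{[2]})\cdot\zeta_j(x)\zeta_j(y).\tag{2.1}$$
Put $D_j^0=\{\zeta_j=0\}$ and $D_j^\infty=\{\zeta_j=\infty\}$, so that $M=\sum_j(D_j^0+D_j^\infty)$. On each fibre $\bar G_s$, the divisors $D_j^0$ and $D_j^\infty$ are disjoint and numerically equivalent, hence nef.

In §§2–7, $L$ is a high multiple of a symmetric, rigidified, relatively ample bundle on $\mathcal A$, and $H=L+M$. For $N\ge1$ the map $[N]$ extends to $\bar{\mathcal G}$, and
$$[N]^*L=N^2L,\qquad [N]^*H=NH+(N^2-N)L.\tag{2.2}$$
After shrinking $S$, we may choose the following data.

- A basis $f=(f_p)$ of sections of $L$, giving a projectively normal embedding of $\mathcal A$.
- A basis $W=(W_0,\dots,W_l)$ of $T$-eigensections of $H$, containing the $f_p\mathbf 1_M$ and embedding $\bar{\mathcal G}$ in $\mathbb P^l\times S$. Here $\mathbf 1_M$ is the canonical section of $M$.
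- A basis $\partial_1,\dots,\partial_\gamma$ of invariant vector fields on $\mathcal G/S$. They commute and extend to $\bar{\mathcal G}$.

The sections of $H$ of weight $\chi\in\{-1,0,1\}^t$ are $\zeta^\chi$ times the sections of a very ample twist of $L$. So the set $\mathcal W_j^0$ of coordinates with $\chi_j\ge0$ generates the ideal of $D_j^0$. Likewise the set $\mathcal W_j^\infty$ of those with $\chi_j\le0$ generates the ideal of $D_j^\infty$.

### 2.2. Heights

Sums over places $v$ carry the usual weights, and $\|\cdot\|_v$ is the maximum norm. Put $h(x)=h(W(x))$, and let $h(s)$ be 1 plus the Weil height of $s$. We write $O_v$ for a quantity bounded by $C\log^+\|s\|_v+c_v$, where $C,c_v$ are constants and $c_v=0$ above almost all primes. Thus $\sum_vO_v=O(h(s))$.

Suppose that sections $\sigma_i$ generate a line bundle on a projective $S$-scheme. Any other section is integral over $\mathcal O(S)[(\sigma_i)]$. Hence two generating families define $v$-adic metrics whose logarithms differ by $O_v$. The same holds at complex points. So the usual identities for local heights hold up to $O_v$.

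Tate's limit now gives the Néron–Tate height $\hat h_L=h\circ f+O(h(s))$. For the toric part, consider the local heights
$$\lambda^0_{j,v}=\log\|W\|_v-\log\|\mathcal W_j^0\|_v,\qquad \lambda^\infty_{j,v}=\log\|W\|_v-\log\|\mathcal W_j^\infty\|_v .$$
Their minimum is 0. Their difference is additive up to $O_v$, by (2.1) on the closure of the graph of addition. Tate's limit therefore gives homomorphisms $\lambda_{j,v}$ from $G_s(\bar{\mathbb Q})$ to $\mathbb R$ with
$$\lambda^0_{j,v}=\max(\lambda_{j,v},0)+O_v,\qquad\lambda^\infty_{j,v}=\max(-\lambda_{j,v},0)+O_v.\tag{2.3}$$
Put $\hat h_M=\sum_{v,j}|\lambda_{j,v}|$ and $\hat h=\hat h_L+\hat h_M$. Then $\hat h_L^{1/2}$ and $\hat h_M$ are seminorms on $G_s(\bar{\mathbb Q})\otimes\mathbb Q$, and for some constant $C_0$,
$$|h(x)-\hat h(x)|\le C_0h(s),\qquad \hat h(Nx)\le N^2\hat h(x).\tag{2.4}$$

### 2.3. Prepared families and thin sets

We regard tangent spaces of subvarieties of $G$ as subspaces of $\operatorname{Lie}G$. An invariant vector field tangent to a subvariety $X$ has a flow preserving $X$. Hence, for every nonempty analytic open set $U\subset X^{\rm sm}(\mathbb C)$,
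$$\bigcap_{x\in U}T_xX=\operatorname{Lie}\operatorname{Stab}(X).\tag{2.5}$$
By analytic continuation, the span of these $T_xX$ is also independent of $U$.

Call a closed subvariety $\mathcal X\subset\mathcal G$ *prepared* if:

- its closure in $\bar{\mathcal G}$ is flat over $S$, with geometrically integral fibres $\bar X_s$ of dimension $n\ge1$;
- every geometric fibre $X_s$ has finite stabilizer, and its tangent spaces at smooth points span $\operatorname{Lie}G_s$.

In §§2–7, $\mathcal X$ is prepared. Its fibred powers are then irreducible. "General $s$" means all $s$ in some dense open subset of $S$.

A subset of $X_s$ is *$q$-thin* if some form of degree $q$ in $W$ vanishes on it but not on $X_s$. This property persists when $q$ increases.

**Lemma 2.1.** *Let $\mathcal V\subset\mathcal X^{[m]}$ be dense and open. There is $q$ such that, for general $s$, every $\Sigma\subset X_s$ with $\Sigma^m\cap\mathcal V=\emptyset$ is $q$-thin.*

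*Proof.* Choose a form $F$ of multidegree $(q,\dots,q)$ over $\mathcal O(S)$ that vanishes on the complement of $\mathcal V$ but not on $\mathcal X^{[m]}$. For general $s$ it does not vanish on $X_s^m$. Let $j<m$ be maximal such that $F$ is nonzero at some point of $\Sigma^j\times X_s^{m-j}$. Freeze all entries of that point except the $(j+1)$-st. The resulting form vanishes on $\Sigma$ but not on $X_s$. ∎

**Lemma 2.2.** *There is a dense open set $\mathcal X^\circ\subset\mathcal X$ that meets no positive-dimensional coset contained in a fibre $X_s$.*

*Proof.* Consider the pairs $(x,[u])\in\mathcal X\times\mathbb P^{\gamma-1}$ such that $(\sum u_p\partial_p)^kF(x)=0$ for all $k$ and all local equations $F$ of $\mathcal X$. They form a closed set, with closed image $\mathcal Z\subset\mathcal X$. Over $\mathbb C$ the condition says that $x+\exp(\mathbb Cu)\subset X_s$. Taking Zariski closures, we see that $Z_s$ is the union of the positive-dimensional cosets in $X_s$.

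The group $G_s$ has only countably many connected algebraic subgroups $B$, because $\operatorname{Lie}B$ is spanned by periods. For $B\ne0$, the closed set $\{x:x+B\subset X_s\}$ is a proper subset of $X_s$. Countably many such sets cannot cover $X_s(\mathbb C)$. So we can take $\mathcal X^\circ=\mathcal X\setminus\mathcal Z$. ∎

## 3. Non-degeneracy

Over a small ball $\mathbb B\subset S(\mathbb C)$, trivialize $\operatorname{Lie}\mathcal G=\mathbb C^t\times\mathbb C^g$ with $\operatorname{Lie}T=\mathbb C^t$. The periods of $G_s$ are generated by $2\pi i\mathbb Z^t$ and the $2g$ columns of a holomorphic matrix $\Omega(s)$. Every $z\in\operatorname{Lie}G_s$ can be written uniquely as
$$z=w+\Omega(s)b,\qquad w\in\mathbb C^t,\quad b\in\mathbb R^{2g}.$$
Define
$$\nabla=dz-(d\Omega)\,b=dw+\Omega\,db .$$
This is a real-analytic $(1,0)$-form with values in $\operatorname{Lie}\mathcal G$. It is invariant under periods and independent of the choices, so it is defined on $\mathcal G(\mathbb C)$. It is the identity on vertical vectors, additive for the group law, and invariant under $T(\mathbb C)$. In particular $[N]^*\nabla=N\nabla$.

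Put $m=\dim\mathcal X$ and
$$\phi:\mathcal X^{[m+1]}\to\mathcal G^{[m]},\qquad(x_0,\dots,x_m)\mapsto(x_1-x_0,\dots,x_m-x_0).$$
Call $\mathcal X$ *non-degenerate* if $\nabla\circ d\phi$ is injective at some smooth complex point.

**Proposition 3.1.** *Suppose that $\mathcal X$ is degenerate. Then there are a proper closed subset $S'\subset S$, a variety $Z$, a dominant morphism $Z\to S$ and a morphism $Z\to S'$, all over $\bar{\mathbb Q}$, such that the two pull-backs of $(\mathcal G,\mathcal X)$ to $Z$ are isomorphic up to translating $\mathcal X$ by a section.*

*Proof.* **A tangent vector field.** For $x\in X_s^{\rm sm}$, let $V_x\subset T_sS\oplus\operatorname{Lie}G_s$ be the isomorphic image of $T_x\mathcal X$ under the projection to $S$ and $\nabla$. Put $V(s)=\bigcap_xV_x$. The kernel of $\nabla\circ d\phi$ at $(x_0,\dots,x_m)$ is $\bigcap_iV_{x_i}$. Since $\dim V_x=m$, this equals $V(s)$ for suitable $x_i$. Hence $V(s)\ne0$ for every $s$.

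Choose a point where $\dim V(s)$ is minimal, and extend the corresponding $x_i$ to local sections. By semicontinuity, $V(s)=\bigcap_iV_{x_i(s)}$ nearby, and these spaces form a smooth vector bundle. On a small ball $\mathbb B$, choose a nowhere vanishing smooth section $(v(s),u(s))$. By (2.5), $v(s)\ne0$. The real vector field
$$\dot s=v(s),\qquad\dot z=u(s)+(\partial_v\Omega)\,b(s,z)\tag{3.1}$$
is tangent to the lift of $\mathcal X$ at all smooth points of the fibres.

**It is holomorphic in $z$.** Fix $s$, and write the real-linear map $z\mapsto(\partial_v\Omega)b$ as $Pz+Q\bar z$. Let $U$ be a small connected open piece of the lift of $X_s^{\rm sm}$. Let $F$ be a system of local holomorphic equations for the lift of $\mathcal X$. The function
$$(z,z')\longmapsto dF_{(s,z)}\big(v,\;u+Pz+Q\overline{z'}\big)$$
on $U\times U$ is holomorphic in $z$, antiholomorphic in $z'$, and zero on the diagonal. It therefore vanishes identically.

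Differentiating in $z'$ gives $Q\,\overline{T_{z'}U}\subset T_zU$ for all $z,z'\in U$. The spaces $T_zU$ have zero intersection, and the spaces $T_{z'}U$ span $\operatorname{Lie}G_s$. Hence $Q=0$.

**Integration.** The flow of (3.1) thus consists of complex affine maps $\operatorname{Lie}G_s\to\operatorname{Lie}G_{s'}$. Since $P\mathbb C^t=0$ and $P\Omega=\partial_v\Omega$, their linear parts fix $\mathbb C^t$ pointwise and carry $\Omega(s)$ to $\Omega(s')$. The linear parts therefore induce holomorphic isomorphisms $G_s\to G_{s'}$ that are the identity on $T$. These extend to the compactifications, so they are algebraic.

For small times the flow carries an open piece of $X_s$ into $X_{s'}$. Hence $(G_s,X_s)$ and $(G_{s'},X_{s'})$ are isomorphic up to translation.

Start at a point $s\in\mathbb B$ that is generic over $\bar{\mathbb Q}$. Its trajectory is uncountable, so it contains a point $s'$ with a coordinate, say $s_1'$, transcendental over $\bar{\mathbb Q}(s)$. Spread out the isomorphism and the translation over a $\bar{\mathbb Q}$-variety $Z_0$. The map $(s,s_1'):Z_0\to S\times\mathbb A^1$ is dominant. For general $c\in\bar{\mathbb Q}$, take $S'=\{s_1=c\}$, and let $Z$ be a component of $\{s_1'=c\}\subset Z_0$ that dominates $S$. ∎

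## 4. Parameters of large height

**Proposition 4.1.** *Let $\mathcal Y\subset\mathcal G$ be a closed subvariety of dimension $e\ge1$. Suppose that $\nabla$ is injective on its tangent space at some smooth complex point. Then $h(s)\ll1+\hat h(y)$ for all algebraic points $y$ in a dense open subset of $\mathcal Y$, where $s$ is the image of $y$ in $S$.*

*Proof.* Throughout, $N$ is a power of 2.

**The forms.** Let $\psi=\log(1+\sum|s_i|^2)$, so that $\sigma=dd^c\psi$ is the Fubini–Study form of $\mathbb P^\nu$. Let $\omega_0$ and $\theta$ be the Fubini–Study curvature forms of $H$ and $L$. Then $\omega=\omega_0+\sigma$ is a Kähler form on $\bar{\mathcal G}(\mathbb C)$.

The bundle $L$ on $\mathcal A(\mathbb C)$ has a unique smooth metric that is trivial along the zero section and has translation-invariant curvature on each fibre. By uniqueness, $[2]^*L=4L$ is an isometry. Let $\beta$ be the curvature, known as the Betti form.

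In the coordinates $(s,b)$, a coefficient $c$ of $\beta$ involving $j\le1$ differentials $db$ satisfies $2^jc(s,2b)=4c(s,b)$. It is bounded on each fibre, so it is zero. Hence $\beta$ is semipositive, and its kernel is that of the $\mathbb C^g$-component $\nabla_{\rm ab}$ of $\nabla$.

By §2.2 and Tate's argument, $\beta=\theta+dd^cu$ with $u$ smooth and $|u|\ll1+\psi$. Applying §2.2 to $[2]^*H=2H+2L$ and iterating, we get
$$[N]^*\omega_0=N\omega_0+(N^2-N)\beta+dd^cu_N,\qquad|u_N|\ll N(1+\psi).\tag{4.1}$$
Indeed, one can take $u_{2N}=2u_N+u_2\circ[N]$.

Let $\rho$ be the maximal complex rank of $\nabla_{\rm ab}$ on $\mathcal Y^{\rm sm}$, so that $\beta^{\rho+1}=0$ there. We claim that
$$\int_{\mathcal Y}[N]^*\omega^e\gg N^{e+\rho},\qquad\int_{\mathcal Y}[N]^*\omega^{e-1}\wedge\sigma\ll N^{e+\rho-1}.\tag{4.2}$$

**The lower bound.** By real analyticity, there is a smooth point at which $\nabla$ is injective and $\nabla_{\rm ab}$ has rank $\rho$. Choose $I\subset\{1,\dots,t\}$ with $|I|=e-\rho$ such that the hermitian form
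$$\eta=|\nabla_{\rm ab}|^2+\sum_{j\in I}|\nabla_j|^2$$
is positive definite on $T\mathcal Y$ at that point. Then $\eta\gg\omega$ on a small relatively compact neighbourhood $U\subset\mathcal Y^{\rm sm}$.

The form $\eta$ is pulled back from the quotient of $\mathcal G$ by the factors $\mathbb G_m$ with index outside $I$. Over a closed ball in $S$, the inequalities $|\operatorname{Re}w_j|\le1$ for $j\in I$ define a compact subset of that quotient. Its preimage $\mathcal K\subset\bar{\mathcal G}$ is compact, so $\omega\gg\eta$ on $\mathcal K$.

By the pigeonhole principle, $U$ has a subset $U_N$ of volume $\gg N^{-|I|}$ on which each $\operatorname{Re}w_j$, $j\in I$, varies by at most $1/N$. Some $\tau\in T(\mathbb C)$ translates $[N]U_N$ into $\mathcal K$. On $U_N$ we then have
$$[N]^*\tau^*\omega\gg N^2\eta\gg N^2\omega.$$
Therefore $\int_{\mathcal Y}[N]^*\tau^*\omega^e\gg N^{2e-|I|}=N^{e+\rho}$. This integral is a degree, and $\tau$ acts linearly on $W$, so the integral does not depend on $\tau$.

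**The upper bound.** We use a standard comparison. Let $\alpha$ and $\alpha'$ be smooth closed semipositive $(1,1)$-forms on $\bar{\mathcal G}(\mathbb C)$, and let $\Theta$ be a product of $e-1$ such forms. Suppose that $\alpha=\alpha'+dd^c\varphi$, with $\varphi$ smooth and every set $\{\varphi\ge-R\}$ compact. Then
$$\int_{\mathcal Y}\alpha\wedge\Theta\le\int_{\mathcal Y}\alpha'\wedge\Theta.$$
To see this, take a smooth convex function $\chi$ that vanishes below $-R-1$ and has slope 1 above $-R$. The form
$$\alpha'+dd^c\chi(\varphi)=(1-\chi')\alpha'+\chi'\alpha+\chi''\,d\varphi\wedge d^c\varphi$$
is semipositive and equals $\alpha$ on $\{\varphi>-R\}$. Also $\int dd^c\chi(\varphi)\wedge\Theta=0$, by Stokes' theorem on the closure of $\mathcal Y$ in $\bar{\mathcal G}$. Now let $R\to\infty$.

Apply this to one factor $[N]^*\omega$ at a time, with $\varphi=u_N-CN\psi$ for a large constant $C$. By (4.1), the second integral in (4.2) is
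$$\ll\int_{\mathcal Y}(N\omega+N^2\beta)^{e-1}\wedge\omega\ll N^{e-1+\rho}\sum_i\int_{\mathcal Y}\beta^i\wedge\omega^{e-i}.$$
The last integrals are finite: the same comparison replaces $\beta$ by $\theta+C\sigma$, which turns them into degrees. This proves (4.2).

**Conclusion.** On a projective closure of the graph of $y\mapsto(W(Ny),s)\in\mathbb P^l\times\mathbb P^\nu$, consider the nef bundles $F=\mathcal O(1,1)$ and $F'=\mathcal O(0,1)$. The integrals in (4.2) are $(F^e)$ and $(F^{e-1}F')$. Fix $N$ so large that $(F^e)>e(C_0+2)(F^{e-1}F')$.

By Siu's criterion [La, Theorem 2.2.15], $F-(C_0+2)F'$ is big. Hence $h(Ny)\ge(C_0+1)h(s)-O(1)$ on a dense open set. By (2.4), $N^2\hat h(y)\ge h(s)-O(1)$ there. ∎

## 5. Parameters of bounded height

**Proposition 5.1.** *For every $h_0$ there are $R\ge1$, $\epsilon>0$ and a dense open set $\mathcal V\subset\mathcal X^{[R]}$ such that every $(x_1,\dots,x_R)\in\mathcal V(\bar{\mathbb Q})$ with $h(s)\le h_0$ satisfies $\max_i\hat h(x_i)>\epsilon$.*

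The idea is as follows. For $N$ a large power of 2, the map $[N]$ has bounded degree on $X$ but contracts 2-adically. This forces a determinant to be highly divisible by $N$. A basis built from successive doublings keeps all other contributions to $O(\log N)$ per row.

*Proof.* In Steps 1 and 2, $X\subset G$ is the geometric generic fibre.

**Step 1: a spanning set.** Apply Fujita's vanishing theorem [La, Theorem 1.4.35] to the ideal of the graph of $[2]$ in $\bar G\times\bar G$. For a large fixed $k$, it shows that
$$H^0(kH)\otimes[2]^*H^0(kH+F)\longrightarrow H^0\big(kH+[2]^*(kH+F)\big)$$
is surjective for every nef $F$. We may also assume that monomials in $W$ span $H^0(kH)$.

Put $J=(2n+1)\log_2N$ and
$$\mathcal L=\sum_{0\le j<J}[2^j]^*(kH)=DH+D'L,\qquad D\asymp N^{2n+1},\quad D'\asymp D^2.$$
By induction on the number of summands, $H^0(\bar G,\mathcal L)$ is spanned by the *words*
$$y\longmapsto\prod_{0\le j<J}\big(\text{a monomial of degree }k\text{ in }W(2^jy)\big).$$
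Choose words $w_1,\dots,w_R$ whose restrictions to $Y=[N]\bar X$ form a basis of the image of $H^0(\bar G,\mathcal L)$. There are at most $(l+1)^{kJ}$ words, so $\log R\ll\log N$.

**Step 2: a dimension count.** We claim that there is an integer $C_1$ such that, for all large $N$, all $s$, and $1\le E\le N$,
$$h^0(\bar X_s,\;EH+[N]^*\mathcal L)\le C_1R.\tag{5.1}$$

Put $n'=\dim\pi(X)$, so that intersection numbers on $\bar X$ involving $L^{n'+1}$ vanish. By (2.2) and flatness, the very ample bundle in (5.1) has degree $\ll(ND)^{n+n'}$. Its $h^0$ is at most its degree plus $n$. So it suffices to show that $R\gg(ND)^{n+n'}$.

The degree of $[N]:\bar X\to Y$ is at most $|\operatorname{Stab}X|$. The projection formula therefore gives
$$(L^{n'}H^{n-n'}\cdot Y)\asymp N^{n+n'}.$$
This number equals $d_1d_2$, where $d_1=\deg_L\pi(Y)$ and $d_2$ is the $H$-degree of the generic fibre of $Y\to\pi(Y)$.

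In characteristic 0, the forms of degree $a\ge2\delta$ on an integral projective scheme of dimension $e$ and degree $\delta$ span a space of dimension at least $\delta(a/2)^e/e!$. Indeed, choose linear forms $\ell_0,\dots,\ell_e$ giving a finite projection, and a linear form $\ell$ such that $\ell/\ell_0$ is a primitive element. The products of $\ell^i$, $0\le i<\delta$, with the monomials of degree $a-i$ in $\ell_0,\dots,\ell_e$ are independent.

Apply this to $\pi(Y)$ in degree $D'$, and to the generic fibre of $Y\to\pi(Y)$ in degree $D$. Products of the two independent families are independent on $Y$. Thus
$$R\gg d_1(D')^{n'}\cdot d_2D^{n-n'}\gg(ND)^{n+n'},$$
which proves (5.1).

**Step 3: many sections are 2-adically small.** Renumber so that $\xi=W_1/W_0$ is nonconstant on $X$. On a dense affine open set $\mathcal U\subset\mathcal X$ where $W_0\ne0$, choose a vector field $\vartheta=\sum_pc_p\partial_p$, with $c_p\in\mathcal O(\mathcal U)$, that is tangent to the fibres and satisfies $\vartheta\xi=1$.

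Let $\mathcal V\subset\mathcal U^{[R]}$ be the open set where
$$\Delta=\det\big(w_j(Nx_i)\big)_{i,j}\ne0.$$
It is nonempty by the choice of the $w_j$. Fix an integer $\mu\ge1$, put $E=2C_1\mu^\gamma$, and assume $N\ge E$. Let $(x_i)\in\mathcal V(\bar{\mathbb Q})$. Work over a number field containing all the data, and fix a place $v\mid2$.

For a linear combination $P$ of $w_1,\dots,w_R$, let $\|P\|$ be the maximum $v$-adic norm of its coefficients. Near a point $y$, trivialize $\mathcal L$ by the word $\prod_jW_{p_j}(2^j\,\cdot)^k$, where $W_{p_j}$ is a $v$-adically largest coordinate of $2^jy$. Values at $y$ are taken in this trivialization, so all words have $v$-integral values.

**Claim.** *Every subspace $V\subset\langle w_1,\dots,w_R\rangle$ of dimension at least $R/2$ contains an element $P$ with $\|P\|=1$ and*
$$|P(Nx)|_v\le B_v(x)^{2\mu+E}\,|N|_v^\mu\qquad\text{for }x=x_1,\dots,x_R.$$
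*Here $B_v(x)=\max(1,\max_{c\in\mathcal C}|c(x)|_v)$, for a finite set $\mathcal C\subset\mathcal O(\mathcal U)$ that depends on $\mu$ but not on $N$.*

To prove this, consider the sections
$$\Phi(x,y)=\sum_{i=0}^EW_0(x)^{E-i}W_1(x)^iP_i(y),\qquad P_i\in V,$$
on $\bar X_s\times\bar G_s$. Require all $y$-derivatives $\partial^\alpha\Phi$ with $|\alpha|<\mu$ to vanish on the graph $y=Nx$.

Once the lower derivatives vanish, each $\partial^\alpha\Phi$ restricts to a well-defined section of $EH+[N]^*\mathcal L$ on $\bar X_s$. By (5.1), we impose at most $\mu^\gamma C_1R<(E+1)R/2$ linear conditions. So there is a solution with $\max_i\|P_i\|=1$.

Let $x$ be one of the given points, and use the trivialization at $Nx$. Near $x$ on $X_s$, define
$$u_{i,\alpha}=\partial^\alpha(P_i\circ[N])=N^{|\alpha|}(\partial^\alpha P_i)\circ[N].$$
On each chart $W_p\ne0$, the derivatives of the affine coordinates are fixed polynomials in those coordinates, with coefficients in $\mathcal O(S)$. Put these coefficients in $\mathcal C$. Differentiating through $[2^j]$ only introduces a factor $2^j$. The Leibniz rule and the ultrametric inequality give
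$$|u_{i,\alpha}(x)|_v\le\big(|N|_vB_v(x)\big)^{|\alpha|}.\tag{5.2}$$

We also have
$$\sum_i\xi^iu_{i,\alpha}=0\quad(|\alpha|<\mu),\qquad\vartheta u_{i,\alpha}=\sum_pc_p\,u_{i,\alpha+e_p},$$
where $e_p$ is the $p$-th unit multi-index. Apply $\vartheta^0,\dots,\vartheta^E$ to the first relation. The matrix $(\vartheta^j\xi^i)_{0\le i,j\le E}$ is triangular with diagonal entries $j!$, so it is invertible over $\mathcal O(\mathcal U)$.

It follows that each $u_{i,\alpha}$ with $|\alpha|<\mu$ is a linear combination of the $u_{i',\alpha'}$ with $|\alpha|<|\alpha'|\le|\alpha|+E$. The coefficients lie in $\mathcal O(\mathcal U)$ and depend only on $E$. Put them in $\mathcal C$ as well.

Starting from $u_{i,0}$, at most $\mu$ rounds of substitution leave only terms with $\mu\le|\alpha'|<\mu+E$. By (5.2), every $P_i$ satisfies the claimed bound. One of them has norm 1, and this proves the Claim.

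**Step 4: the product formula.** Divide the $i$-th row of the normalized matrix $(w_j(Nx_i))$ by a number of absolute value $B_v(x_i)^{2\mu+E}$. The resulting matrix $\mathsf A$ has $v$-integral entries.

In its Smith normal form, the elementary divisors of absolute value greater than $|N|_v^\mu$ correspond to a subspace on which $\|\mathsf AP\|>|N|_v^\mu\|P\|$ for all $P\ne0$. By the Claim, there are fewer than $R/2$ of them. Writing $\|\Delta\|_v$ for the absolute value of the normalized determinant, we obtain
$$\|\Delta\|_v\le|N|_v^{\mu R/2}\prod_iB_v(x_i)^{2\mu+E}\qquad(v\mid2).$$
At the other finite places $\|\Delta\|_v\le1$, and at infinite places $\|\Delta\|_v\le R!$. The product formula says that
$$\sum_v\log\|\Delta\|_v=-k\sum_{i=1}^R\sum_{0\le j<J}h(2^jNx_i).$$

Put $\epsilon=(2^JN)^{-2}$. Suppose that $h(s)\le h_0$ and $\hat h(x_i)\le\epsilon$ for all $i$. By (2.4), all the $h(x_i)$ and $h(2^jNx_i)$ are at most $1+C_0h_0$. In particular $\sum_v\log B_v(x_i)$ is bounded in terms of $\mu$ and $h_0$. Dividing by $R$ gives
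$$\frac\mu2\log N\le\log R+kJ(1+C_0h_0)+C(\mu,h_0)\le C'(h_0)\log N+C(\mu,h_0).$$
The constant $C'(h_0)$ does not depend on $\mu$. Choosing first $\mu>2C'(h_0)$ and then $N$ large gives a contradiction. ∎

## 6. Vojta's inequality in a family

The following is [Di, Theorem 1.1] with equal factors and with the parameters $\theta=1$, $\omega=0$, $t_1=t_2=\tau$. It is a version of [R4, Théorème 1.2]. Here $h(V)$ is the height of a projective variety, defined through its Chow form.

**Theorem 6.1 (Rémond, Dill).** *Let $V\subset\mathbb P^l$ be a projective variety of positive dimension over $\bar{\mathbb Q}$. Let $m\ge2$, let $b_1,\dots,b_m$ and $\tau$ be positive integers, and put $\mathcal N=\mathcal O(b_1,\dots,b_m)$. Let $\tilde V\to V^m$ be a morphism of projective varieties that is an isomorphism over an open set $U$, and let $x\in U(\bar{\mathbb Q})$. Let $\mathcal M$ be a nef bundle and $\mathcal P$ a very ample bundle on $\tilde V$. Assume the following.*

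1. *An injection $\mathcal P\to\tau\mathcal N$, invertible on $U$, sends the coordinates $\Xi$ of a projective embedding by $\mathcal P$ to monomials.*
2. *An injection $\mathcal P-\mathcal M\to\tau\mathcal N$, invertible on $U$, sends a generating family $Z$ of sections to forms whose coefficients have joint height at most $\delta\sum b_i$, where $\delta\ge1$.*
3. *For all closed subvarieties $Y_i\subset V$ with $x_i\in Y_i$, the strict transform $\tilde Y$ of $\prod Y_i$ satisfies $(\mathcal M^{\dim\tilde Y}\cdot\tilde Y)\ge\prod b_i^{\dim Y_i}$.*

*There is $c$, depending only on $m,l,\deg V,\tau$ and $|Z|$, such that if $b_i\ge cb_{i+1}$ for $i<m$ and $h(x_i)\ge c(h(V)+\delta)$ for all $i$, then*
$$\sum_ib_ih(x_i)\le c\,\big(h(\Xi(x))-h(Z(x))\big).$$

The *level* of $x\in G_s(\bar{\mathbb Q})$ is the integer $k$ with $4^k\le h(s)+\hat h(x)<4^{k+1}$. Points $x,x'$ of levels $k,k'$ are *$\epsilon$-aligned* if
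$$\hat h_L(2^{-k}x-2^{-k'}x')+\hat h_M(4^{-k}x-4^{-k'}x')\le\epsilon .$$

**Proposition 6.2.** *There are $\epsilon>0$ and an integer $C\ge1$ such that no fibre $X_s^\circ(\bar{\mathbb Q})$ contains pairwise $\epsilon$-aligned points $x_1,\dots,x_{n+1}$ whose levels satisfy $4^{k_1}\ge Ch(s)$ and $k_{i+1}\ge k_i+C$.*

*Proof.* Suppose such points are given. Put $m=n+1$, $a_i=2^{k_m-k_i}$ and $b_i=a_i^2$. Indices $i$ are taken modulo $m$, and a superscript $(i)$ denotes pull-back from the $i$-th factor. We apply Theorem 6.1 to $V=\bar X_s$. Its degree is constant. Its Chow point is a morphism of $s$, so $h(V)\ll h(s)$.

**The bundle $\mathcal M$.** Let $\mathcal I_{ij}$ be the ideal on $V^m$ generated by the monomials
$$W_p(x_i)^{b_i}W_q(x_{i+1})^{b_{i+1}},\qquad(W_p,W_q)\in(\mathcal W_j^0\times\mathcal W_j^\infty)\cup(\mathcal W_j^\infty\times\mathcal W_j^0).$$
Locally it is generated by the numerator and denominator of $\zeta_j(x_i)^{b_i}/\zeta_j(x_{i+1})^{b_{i+1}}$. Let $\tilde V$ be the blow-up of $\mathcal I=\prod_{i,j}\mathcal I_{ij}^4$. Write $E_{ij}$ for the divisor defined by $\mathcal I_{ij}$, and put $E=4\sum E_{ij}$.

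By (2.1), the map $b_ix_i-b_{i+1}x_{i+1}$ extends to a morphism $\varphi_i:\tilde V\to\bar G_s$, and
$$\varphi_i^*M=b_iM^{(i)}+b_{i+1}M^{(i+1)}-2\sum_jE_{ij}.$$
Put $\mathcal L^\pm=\sum_i(a_i\pi x_i\pm a_{i+1}\pi x_{i+1})^*L$. The parallelogram law gives $\mathcal L^++\mathcal L^-=4\sum b_iL^{(i)}$. Define the nef bundle
$$\mathcal M=\mathcal L^-+2\sum_i\varphi_i^*M=4\mathcal N-\mathcal L^+-E.$$

**Hypotheses 1 and 2.** Take $\tau=8t+4$ and $\mathcal P=\tau\mathcal N-E$. The generators of $\mathcal I$ are monomials of multidegree $8tb$. Their products with all monomials of multidegree $4b$ form a system $\Xi$ that embeds the blow-up.

The bundle $\mathcal P-\mathcal M=8t\mathcal N+\mathcal L^+$ is generated by the family $Z$ of all products
$$\prod_iW_{p_i}(x_i)^{8tb_i}\,f_{q_i}(a_i\pi x_i+a_{i+1}\pi x_{i+1}).$$
The size of $Z$ is fixed. Inject this bundle into $\tau\mathcal N$ by multiplying by a section
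$$\prod_i\mathbf 1_M(x_i)^{4b_i}f_{q_i'}(a_i\pi x_i-a_{i+1}\pi x_{i+1})$$
that is nonzero at the given point. Let $U\subset X_s^m$ be its nonvanishing locus.

By projective normality, $f_q(y+y')f_{q'}(y-y')$ is a form of bidegree $(2,2)$ in $f(y),f(y')$, and $f_q(2y)$ is a quartic form in $f(y)$. These are fixed forms over $\mathcal O(S)$. Iterating the quartics expresses $f(a_iy)$ by forms of degree $b_i$ and joint height $O(b_ih(s))$. Thus $Z$ is sent to forms in $W$ of joint height $O(b_1h(s))$, and we may take $\delta\ll h(s)$.

**Hypothesis 3.** The construction of $\mathcal M$ makes sense for all positive integers $a_i$. Fix the $Y_i$, and let $I(a)$ be the intersection number in question. It suffices to prove
$$I(1,\dots,1)\ge1,\qquad I(a)=I(1,\dots,1)\prod_ia_i^{2\dim Y_i}.\tag{6.1}$$

Each $Y_i\cap G_s$ has finite stabilizer, since it contains $x_i\in X_s^\circ$. By (2.5), we can choose smooth points $y_i\in Y_i\cap G_s$ successively so that the dimension of $T_{y_1}Y_1\cap\dots\cap T_{y_i}Y_i$ drops at each step until it is zero. Since $m=n+1$, it reaches zero. So the map $(y_i)\mapsto(y_i-y_{i+1})$ is generically finite on $\prod Y_i$. For $a=(1,\dots,1)$, the bundle $\mathcal M$ is the pull-back of an ample bundle under this map. This proves the first assertion of (6.1).

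For the second, take resolutions $Y_i'\to Y_i$ on which the boundary has simple normal crossings, with components $B_{ik}$. Let $q$ be the total number of components, and put $Y'=\prod Y_i'$. Let $\varpi$ be the blow-up of $\mathcal I$ on $Y'$. We can compute $I(a)$ on this blow-up.

Consider the $\mathbb G_m^q$-torsor over $Y'$ that trivializes the bundles $\mathcal O(b_iB_{ik})$. Their canonical sections define an equivariant map from the torsor to $\mathbb A^q$. It is flat, because both spaces are smooth and all nonempty fibres have dimension $\dim Y'$. Under this map, $\mathcal I$ is the pull-back of a monomial ideal that does not depend on $a$.

Blowing up and proper push-forward commute with flat pull-back, and the equivariant Chow ring of $\mathbb A^q$ is the polynomial ring on the coordinate hyperplanes [EG]. So each $\varpi_*(E^j)$ is a polynomial, independent of $a$, in the classes $b_iB_{ik}$. (Aluffi [Al] computes such polynomials explicitly.)

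Now consider the ring automorphism of $H^*(Y',\mathbb Q)=\bigotimes_iH^*(Y_i',\mathbb Q)$ that multiplies $H^j(Y_i')$ by $a_i^j$. It carries the classes $\varpi_*(E^j)$ and $\mathcal N$ for $(1,\dots,1)$ to those for $a$. It does the same for $\mathcal L^+$, since $[a_i]$ acts on $H^j(A_s)$ by $a_i^j$. On top cohomology it is multiplication by $\prod a_i^{2\dim Y_i}$. This proves (6.1).

**The heights.** For real $\alpha,\beta$, with positive and negative parts $\alpha^\pm,\beta^\pm$, we have
$$2\min(\alpha^++\beta^-,\ \alpha^-+\beta^+)=|\alpha|+|\beta|-|\alpha-\beta|.$$
Apply this with $\alpha=b_i\lambda_{j,v}(x_i)$ and $\beta=b_{i+1}\lambda_{j,v}(x_{i+1})$. By (2.3) and the definitions of $\Xi$ and $Z$, up to $O(b_1h(s))$ we get
$$h(\Xi(x))=\tau\sum_ib_ih(x_i)-4\sum_ib_i\hat h_M(x_i)+2\sum_i\hat h_M(b_ix_i-b_{i+1}x_{i+1}),$$
$$h(Z(x))=8t\sum_ib_ih(x_i)+\sum_i\hat h_L(a_ix_i+a_{i+1}x_{i+1}).$$
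By (2.4), the parallelogram law and alignment, the difference is
$$\sum_i\Big(\hat h_L(a_ix_i-a_{i+1}x_{i+1})+2\hat h_M(b_ix_i-b_{i+1}x_{i+1})\Big)+O(b_1h(s))\le4^{k_m}\big(2m\epsilon+O(1/C)\big).$$

For large $C$ we have $h(x_i)\ge4^{k_i}/2$, and the numerical conditions of Theorem 6.1 hold. That theorem bounds the same difference below by $4^{k_m}/(2c)$. This is a contradiction for small $\epsilon$ and large $C$. ∎

## 7. Counting

In this section $\mathcal X$ is non-degenerate.

**Proposition 7.1 (gap principle).** *There are $\epsilon>0$ and $q$ such that, for general $s\in S(\bar{\mathbb Q})$, a set $\Sigma\subset X_s(\bar{\mathbb Q})$ is $q$-thin whenever*
$$\hat h(x'-x)\le\epsilon\,\big(h(s)+\hat h(x)\big)\qquad\text{for all }x,x'\in\Sigma.$$

*Proof.* The map $\phi$ of §3 is generically finite, and Proposition 4.1 applies to the closure of its image in $\mathcal G^{[m]}$. By generic finiteness, the affine coordinates of $x_0$ are algebraic over the function field of that image. So $h(x_0)\ll h(s)+\sum_ih(x_i-x_0)$ on a dense open set. Together with (2.4), these facts give
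$$h(s)+\hat h(x_0)\le C_2\Big(1+\sum_{i=1}^m\hat h(x_i-x_0)\Big)\tag{7.1}$$
on a dense open subset of $\mathcal X^{[m+1]}$.

Next apply Proposition 5.1 to the prepared family of translates $X_s-x_0$, whose base is a smooth affine dense open subset of $\mathcal X$. The height on this base is $\ll h(s)+\hat h(x_0)$. We obtain $\epsilon'>0$ and a dense open set of tuples $(x_0,x_1',\dots,x_R')$ on which
$$h(s)+\hat h(x_0)\le2C_2\quad\Longrightarrow\quad\max_j\hat h(x_j'-x_0)>\epsilon'.\tag{7.2}$$

Let $\mathcal V\subset\mathcal X^{[1+m+R]}$ be a dense open set on which both statements hold. Take $\epsilon=\min(1/m,\epsilon')/(2C_2)$. If a point of $\mathcal V$ had all its entries in $\Sigma$, then (7.1) would give $h(s)+\hat h(x_0)\le2C_2$. Then $\hat h(x_j'-x_0)\le\epsilon'$ for all $j$, contradicting (7.2). Now apply Lemma 2.1. ∎

**Proposition 7.2.** *There are integers $c,q$ and a dense open set $S_0\subset S$ with the following property. For every algebraically closed $K\supset\bar{\mathbb Q}$, every $s\in S_0(K)$ and every subgroup $\Gamma\subset G_s(K)$ of rank $r$, the set $X_s(K)\cap\Gamma$ is a union of $c^{r+1}$ sets that are $q$-thin.*

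*Proof.* First let $K=\bar{\mathbb Q}$. By Lemma 2.1, $X_s\setminus X_s^\circ$ is thin for general $s$, so we consider only $X_s^\circ\cap\Gamma$. Choose $\epsilon$ small enough for Propositions 6.2 and 7.1.

If $x$ has level $k$, then $\hat h_L^{1/2}(2^{-k}x)\le2$ and $\hat h_M(4^{-k}x)\le4$. By the usual volume argument, a ball of radius 4 for a seminorm in dimension $r$ is a union of at most $(1+16/\eta)^r$ sets of diameter at most $\eta$. So $X_s^\circ\cap\Gamma$ splits into at most $c_1^r$ classes of pairwise $\epsilon$-aligned points, where $c_1$ depends only on $\epsilon$.

Every level satisfies $4^{k+1}>h(s)$. By Proposition 6.2, each class therefore contains at most $(n+1)(C+1)$ different levels. Points of the same class and the same level $k$ satisfy
$$\hat h(x'-x)\le\epsilon4^k\le\epsilon\big(h(s)+\hat h(x)\big).$$
They form a thin set by Proposition 7.1. This proves the case $K=\bar{\mathbb Q}$.

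For general $K$, fix $p$ and a subgroup $\Lambda\subset\mathbb Z^p$ of corank at most $r$. Consider the statement: for every $s\in S_0$, any $p$ points of $X_s$ satisfying the linear relations in $\Lambda$ split into $c^{r+1}$ sets that are $q$-thin. This is a first-order statement with parameters in $\bar{\mathbb Q}$. It holds over $\bar{\mathbb Q}$, hence over $K$.

So every finite subset of $X_s(K)\cap\Gamma$ has the required splitting. By linear algebra, a set is $q$-thin if all its finite subsets are. Compactness of the space of colourings with $c^{r+1}$ colours now gives a splitting of the whole set. ∎

## 8. Proof of Theorem 1.1

**Theorem 8.1.** *Let $S$ be any reduced scheme of finite type over $\bar{\mathbb Q}$, let $\mathcal G/S$ be an extension of an abelian scheme by a split torus, and let $\mathcal X\subset\mathcal G$ be any closed subset. There is $c$ such that, for every algebraically closed $K\supset\bar{\mathbb Q}$, every $s\in S(K)$ and every subgroup $\Gamma\subset G_s(K)$ of rank $r$, the set $X_s(K)\cap\Gamma$ is covered by at most $c^{r+1}$ cosets contained in $X_s$.*

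*Proof.* We use lexicographic induction on $(n,\dim S)$, where $n$ is the largest dimension of a fibre. If $n\le0$, the fibres have bounded cardinality.

Translations are harmless throughout. Replacing $(X_s,\Gamma)$ by $(X_s-x,\langle\Gamma,x\rangle)$ raises the rank by at most one, and $c^{r+2}\le(c^2)^{r+1}$.

By induction on $\dim S$, we may take $S$ irreducible and replace it by any variety étale over it. So we may spread out any construction made on the geometric generic fibre $X\subset G$. We make four reductions.

1. Treating components separately, assume that $X$ is irreducible of dimension $n$.
2. Translating by a section, assume that $0\in X$.
3. Replace $G$ by the connected subgroup generated by $X$, and intersect $\Gamma$ with it. Some sum map $X^k\to G$ is then dominant. By generic smoothness, the tangent spaces of $X$ span $\operatorname{Lie}G$.
4. If $\operatorname{Stab}X$ has positive dimension, divide by its identity component. This lowers $n$, and preimages of cosets are cosets, so induction applies. Thus assume that the stabilizer is finite.

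After shrinking $S$, the family is prepared.

If it is degenerate, Proposition 3.1 identifies each fibre over a dense open subset of $S$, up to translation, with a fibre over $S'$. Since $\dim S'<\dim S$, induction applies.

If it is non-degenerate, Proposition 7.2 covers $X_s(K)\cap\Gamma$, for $s\in S_0(K)$, by $c^{r+1}$ sets $X_s\cap\{F=0\}$. Here $F$ has degree $q$ and does not vanish on $X_s$. These sets are fibres of a single family, parametrized by the pairs $(s,F)$, with fibres of dimension less than $n$. By induction, the points of $\Gamma$ in each of them are covered by $(c')^{r+1}$ cosets contained in $X_s$. This gives $(cc')^{r+1}$ cosets in all. The complement of $S_0$ is handled by induction on $\dim S$. ∎

*Proof of Theorem 1.1.* We return to the notation of §1. It remains to place all the pairs $(G,X)$ in finitely many families. Translation preserves the degree, so assume $0\in X$. Replace $A$ by the abelian subvariety generated by $V=\pi(\bar X)$, and $G$ by its preimage. Put $g=\dim A$ and $n'=\dim V$. There are finitely many possibilities for $(g,t)$.

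We first bound $(L^g)$, as is also done in [GGK]. We may assume $g\ge1$ for this. Since $L$ and $M$ are nef and $L+M$ is ample,
$$\deg_LV\le\big(L^{n'}(L+M)^{\dim X-n'}\cdot\bar X\big)\le d.$$
The sum map $\Sigma:V^g\to A$ is surjective, because the dimensions of $V,V+V,\dots$ increase until they reach $g$. Put $F=\sum_ip_i^*L$, where the $p_i$ are the projections. The class $gF-\Sigma^*L$ is numerically equal to $\sum_{i<j}(p_i-p_j)^*L$, so it is nef. Hence
$$(L^g)\le\big((\Sigma^*L)^gF^{gn'-g}\cdot V^g\big)\le g^g\,(F^{gn'}\cdot V^g)\le g^g(g^2)!\,d^g.$$

Embedded by $3L$, abelian varieties of bounded dimension and degree are fibres of finitely many projective abelian schemes over bases of finite type over $\bar{\mathbb Q}$ [MFK, Chapters 6–7]. Their extensions by $\mathbb G_m^t$ are parametrized by the $t$-th fibred powers of the dual abelian schemes.

On the resulting compactified families, a fixed multiple of $3(L+M)$ is relatively very ample. In that embedding $\bar X$ has bounded degree, so it is cut out set-theoretically by a bounded number of forms of bounded degree. Adjoin the coefficients of these forms to the base. We obtain finitely many families, depending only on $\dim G$ and $d$, among whose fibres every $(G,X)$ occurs. Theorem 8.1 completes the proof. ∎
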